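\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\tu}{\widetilde}
\newcommand{\ovl}{\overline}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\DeclareMathOperator{\Lift}{Lift}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Lifts of Arthur packets to a nonlinear double cover}
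\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be any real form of a simply connected, semisimple, simply laced complex group, and let $\tu G$ be its admissible double cover. We determine the Kazhdan-Patterson lift of the stable character of every Arthur packet of $G$ with real infinitesimal character. The coefficients of the lift are given by characteristic cycles of twisted perverse sheaves on the Adams-Barbasch-Vogan space of $G$. For every nilpotent orbit of the dual Lie algebra, with neutral element $h$, we deduce that the lifts of the unipotent packets consist of exactly the genuine irreducible representations annihilated by the maximal ideal of infinitesimal character $h/4$.
\end{abstract}

\maketitle

\section{Introduction}

Kazhdan and Patterson \cite{KP} proposed to obtain characters of a covering group of $GL(n)$ from characters of $GL(n)$, by summing over the roots of a group element. At the archimedean places this was studied by Tadi\'c \cite{Ta} and by Adams and Huang \cite{AHu}. Adams and Herb \cite{AHe} extended the construction to simply laced groups.

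Let $G$ be a real form of a simply connected, semisimple, simply laced complex group, and let $p:\tu G\to G$ be its admissible double cover. By \cite{AHe} there is a canonical transfer factor $\Delta$ such that, for every stable virtual character $\eta$ of $G$,
\[
\Lift(\eta)(\tu g)=\sum_{h^2=p(\tu g)}\Delta(h,\tu g)\,\eta(h)
\]
is a genuine virtual character of $\tu G$. Adams and Herb compute the lift of a stable sum of standard modules.

The irreducible constituents of a lift are much harder to find, since two Kazhdan-Lusztig matrices intervene and there is a great deal of cancellation. Outside $GL(n)$ they have been studied in particular families. For split $G$, Tsai \cite{Ts2} proved that the constituents of the lift of the trivial representation $\bbC$ are the genuine small representations of \cite{Ts1}. She studied nonsplit groups of type $D$ in \cite{Ts3}. Tsai, Wong and Zhang \cite{TWZ} treat special unipotent representations of complex symplectic and orthogonal groups.

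The trivial representation is the simplest Arthur packet. In this paper we find the lifts of Arthur packets in general, for all real forms at once.

For an infinitesimal character $\lambda$, Adams, Barbasch and Vogan \cite{ABV} arrange the Langlands parameters of $G$ as the orbits $Q$ of symmetric subgroups on a finite union of partial flag varieties. To each $Q$ they attach a stable virtual character $\eta_Q$. An Arthur parameter $\psi$ determines an orbit $Q_\psi$, and the constituents of $\eta_\psi=\eta_{Q_\psi}$ form its Arthur packet. They are unitary by \cite{AIMV}.

To each genuine irreducible representation $\tu\pi$ of infinitesimal character $\lambda/2$ we attach an irreducible \emph{twisted} perverse sheaf $P(\tu\pi)$ on the same space. Its support is the closure of a connected component of an orbit $Q_{\tu\pi}$. Let $m_Q(P)\ge 0$ denote the mean of the multiplicities, in the characteristic cycle of $P$, of the conormal bundles of the components of $Q$. Let $C(\tu\pi)>0$ be the Adams-Herb constant of the Cartan subgroup attached to $\tu\pi$ (see Proposition \ref{p:lift}).

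\begin{theorem}[Main Theorem]\label{t:main}
Let $\lambda$ be a real infinitesimal character, possibly singular or nonintegral. For every orbit $Q$,
\[
\Lift(\eta_Q)=\sum_{\tu\pi}(-1)^{\dim Q_{\tu\pi}-\dim Q}\;C(\tu\pi)\,
\frac{m_Q(P(\tu\pi))}{m_{Q_{\tu\pi}}(P(\tu\pi))}\;\tu\pi ,
\]
where $\tu\pi$ runs over the genuine irreducible representations of infinitesimal character $\lambda/2$. In particular, $\tu\pi$ occurs in $\Lift(\eta_\psi)$ if and only if the characteristic cycle of $P(\tu\pi)$ contains the conormal bundle of a component of $Q_\psi$.
\end{theorem}

Thus the lift of an Arthur packet is a set of genuine representations described by the same microlocal rule as the packet itself. It contains every $\tu\pi$ with $Q_{\tu\pi}=Q_\psi$, just as an Arthur packet contains an $L$-packet. For unipotent parameters the answer can be stated without sheaves.

\begin{theorem}\label{t:unip}
Let $\cO^\vee$ be a nilpotent orbit in the dual Lie algebra, with neutral element $h$. A genuine irreducible representation of $\tu G$ occurs in $\Lift(\eta_\psi)$ for some unipotent Arthur parameter $\psi$ attached to $\cO^\vee$ if and only if its annihilator is the maximal ideal of infinitesimal character $h/4$.
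\end{theorem}

The principal orbit gives the main theorem of \cite{Ts2} without the hypothesis that $G$ is split. See Remark \ref{r:compare} for a comparison with \cite{Ts3}.

\begin{cor}\label{c:triv}
For every real form $G$, the constituents of $\Lift(\bbC)$ are the genuine irreducible representations with infinitesimal character $\rho/2$ and maximal $\tau$-invariant.
\end{cor}

One expects lifting to produce unitary representations. We do not prove that every constituent of $\Lift(\eta_\psi)$ is unitary. We do verify the two conditions on the annihilator in the unitarity criterion of Davis and Mason-Brown \cite{DM}.

\begin{cor}\label{c:unitary}
Every representation in Theorem \ref{t:unip} is weakly unipotent. It is unitary if it is Hermitian and its associated cycle is irreducible in the sense of \cite{DM}.
\end{cor}

The Main Theorem rests on Theorem \ref{t:euler}: the transpose of lifting takes a twisted perverse sheaf to the Euler characteristic of its stalks, up to normalization. The closest earlier result is due to Renard and Trapa \cite{RT}. They interpreted lifting for $GL(n,\bbR)$ geometrically by means of a character multiplicity duality, and suggested that there should be a general framework. Adams and Trapa \cite{AT} established the duality for all simply laced groups and pointed out that it is closely related to lifting. The Hecke operators of Section \ref{s:hecke} come from \cite{RT}, and Proposition \ref{p:dual} is a form of the theorem of \cite{AT}. We prove both, because we need the dual block to live on a specified Adams-Barbasch-Vogan space.

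The paper is organized as follows. Sections 2 and 3 fix notation and recall what is needed about lifting. Section 4 describes the genuine parameters, and Section 5 constructs the dual sheaves. The Main Theorem is proved in Section 6, and its consequences in Section 7.

\section{Some notation}

Let $G$ be as above. The cover $\tu G$ is \emph{admissible}: it is nontrivial over the subgroup $SL(2,\bbR)$ of every real or noncompact imaginary root. It exists and is unique \cite[Section 3]{AT}. Let $K$ and $\tu K$ be the complexified maximal compact subgroups.

Let $\Sigma\supset\Sigma^+$ be the roots and positive roots of the abstract Cartan subalgebra $\fh$, and let $X$ be the weight lattice. We identify roots with coroots by the invariant form with $(\alpha,\alpha)=2$. We regard $\fh^*$ as a Cartan subalgebra of the dual Lie algebra $\fg^\vee$.

Fix a real $\lambda\in\fh^*$. Put
\[
R=\{\alpha\in\Sigma\mid(\lambda,\alpha)\in\bbZ\},\qquad \Lambda=(\lambda+\bbZ R)/2\bbZ R .
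\]
Let $\Pi$ be the set of simple roots of $R^+=R\cap\Sigma^+$, and let $W_R$ be the Weyl group of $R$. We assume that $\lambda$ is nonnegative on $R^+$, and put $S=\{\alpha\in\Pi\mid(\lambda,\alpha)=0\}$.

For $\mu\in\Lambda$, a root $\alpha\in R$ is \emph{even} or \emph{odd} according to the parity of $(\mu,\alpha)$. The even roots are the integral roots of $\mu/2$. Every class in $\Lambda$ has a representative which is \emph{strictly dominant}, meaning positive on $R^+$. Such a representative is regular.

\begin{lemma}\label{l:position}
Let $\theta$ be an involution of a root system. After conjugating by a sequence of reflections in complex simple roots, we may assume that $\theta\alpha>0$ for every complex simple root $\alpha$. In this position the real roots are spanned by the real simple roots, and $\theta$ preserves the set of all other positive roots.
\end{lemma}

\begin{proof}
Reflecting in a complex simple root with $\theta\alpha<0$ lowers the number of positive roots made negative by $\theta$. For the last assertion, reduce modulo the span of the real simple roots.
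\end{proof}

\subsection{Coherent families}
We use coherent families on cosets $\nu+X$, for both $G$ and $\tu G$; see \cite[Chapter 7]{Vgr}. The Weyl group acts by $(w\Phi)(\xi)=\Phi(w^{-1}\xi)$, and may change the coset.

We identify a family with its value at a regular, integrally dominant point. Let $J$ be irreducible and $\alpha$ a simple integral root. Either $\alpha\in\tau(J)$ and $s_\alpha J=-J$, or $s_\alpha J-J$ is a combination of irreducibles with $\alpha$ in their $\tau$-invariants. At an integrally dominant point $\xi$, the value of $J$ is zero if $\tau(J)$ contains a root orthogonal to $\xi$, and is irreducible otherwise. Each irreducible representation of infinitesimal character $\xi$ arises exactly once in this way.

\subsection{Geometric parameters}
Let $G^\vee(\lambda)$ be the connected centralizer of $\exp(2\pi i\lambda)$ in the dual group. It has root system $R$. Let $\cB^\vee$ be its flag variety, and $\cB^\vee_S$ its partial flag variety of type $S$.

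By \cite[Chapter 6]{ABV}, the Langlands parameters of infinitesimal character $\lambda$ are the orbits on a finite union $\cX_S$ of copies of $\cB^\vee_S$. Each copy is indexed by an element $y\in{}^LG\setminus G^\vee$ with $y^2=\exp(2\pi i\lambda)$. The group acting on it is the centralizer $K_y$ of $y$ in $G^\vee(\lambda)$. The corresponding union $\cX$ of copies of $\cB^\vee$ serves for all strictly dominant elements of $\lambda+X$.

For an orbit $Q\subset\cX$, let $I^{st}(Q)$ be the sum of the standard modules of $G$ in its $L$-packet, viewed as a coherent family on $\lambda+X$. It is zero if $Q$ is not relevant for $G$. If these standard modules have Cartan involution $\theta$ on $\fh^*$, then the involution attached to $Q$ is $-\theta$.

For $x\in\cX$ and $\alpha\in\Pi$, let $\ell_\alpha(x)$ be the projective line of type $\alpha$ through $x$. Write $\chi$ for the Euler characteristic with compact supports. Then, for $x\in Q$,
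\begin{equation}\label{e:HS}
s_\alpha I^{st}(Q)=\sum_{Q'}\chi\big((\ell_\alpha(x)\setminus\{x\})\cap Q'\big)\,I^{st}(Q').
\end{equation}
This is the sum of the Hecht-Schmid identities over an $L$-packet. It is the case $q=1$ of the duality of Hecke modules in \cite{V4} and \cite[Chapters 16--17]{ABV}. Accordingly, for a constructible function $f$ on $\cX$ we put
\[
(s_\alpha f)(x)=\int_{\ell_\alpha(x)\setminus\{x\}}f\,d\chi .
\]

If $f$ is constant on orbits, let $m_Q(f)$ be the multiplicity of the conormal bundle of $Q$ in its characteristic cycle. The sign is fixed so that the stalk Euler characteristic of a perverse sheaf has the same cycle as the sheaf. Define
\begin{equation}\label{e:eta}
\eta_Q=(-1)^{\dim Q}\sum_{Q'}m_Q(1_{Q'})\,I^{st}(Q').
\end{equation}
We identify an orbit in $\cX_S$ with the dense orbit in its preimage in $\cX$. The value of \eqref{e:eta} at $\lambda$ is then the stable character $\eta_Q$ of \cite[Chapter 19]{ABV}, restricted to $G$ and with the Kottwitz sign of $G$ omitted.

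\section{Kazhdan-Patterson lifting}

Let $\gamma=(\tu H,\tu\Gamma,\ovl\gamma)$ be a genuine regular character of infinitesimal character $\mu/2$, with $\mu$ strictly dominant. We write $I(\gamma)$ and $J(\gamma)$ for its standard and irreducible modules. Identifying $\ovl\gamma$ with $\mu/2$ turns the Cartan involution into an involution $\theta_\gamma$ of $\fh^*$. We normalize $\Lift$ as in \cite[Corollary 19.8]{AHe}.

\begin{prop}\label{p:lift}
Let $\mu\in\lambda+X$.
\begin{itemize}
\item[(a)] If $\Phi$ is a stable coherent family on $\lambda+X$, then
\[
(\Lift_\mu\Phi)(\nu)=\Lift(\Phi(2\nu))
\]
is a coherent family on $\mu/2+X$. Moreover $w\Lift_\mu=\Lift_{w\mu}w$ for $w\in W_R$.
\item[(b)] For $\gamma$ as above, $I(\gamma)$ occurs in the standard module expansion of $\Lift_\mu I^{st}(Q)$ for exactly one orbit $Q=Q(\gamma)$. Its coefficient is a constant $C(H)>0$. The involution of $Q(\gamma)$ is $-\theta_\gamma$.
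\item[(c)] Given $\mu$, the conjugacy class of $\gamma$ is determined by $\theta_\gamma$ and the central character of $\gamma$.
\end{itemize}
\end{prop}

\begin{proof}
The first statement of (a) is proved in \cite[Section 4]{Ts2}, and the second is immediate from the definition.

For the rest we use \cite[Proposition 10.11, Definition 17.5, Corollary 19.8]{AHe}, which are also recalled in \cite[Section 3]{Ts2}. Let $(\tu\zeta,\zeta)$ be the lifting data on $H$. In terms of modified regular characters, $\gamma$ is a constituent of the lift of $\gamma_1=(H,\Gamma,\ovl\gamma_1)$ if and only if
\[
\ovl\gamma_1=2\ovl\gamma,\qquad \Gamma(h)=\zeta(h)\,(\tu\Gamma/\tu\zeta)(h^2)\quad(h\in H).
\]
These equations define a unique $\gamma_1$. The lift of the stable sum containing $I(\gamma_1)$ is $C(H)\sum_iI(\gamma^i)$. Here the $\gamma^i$ are the inequivalent constituents of the lifts of the $w\gamma_1$, with $w$ in the imaginary Weyl group $W_i$, and they have distinct central characters. This proves (b).

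Suppose that $\theta_{\gamma'}=\theta_\gamma$. After conjugation, $\gamma'$ lives on $\tu H$ and $\ovl\gamma'=w\ovl\gamma$ with $w\in W_i$. The characters of $H$ in $\gamma_1'$ and $w\gamma_1$ have the same differential. Both agree with $\zeta$ on the elements $m_\alpha=\alpha^\vee(-1)$, for $\alpha$ real, since these have square $1$ and are fixed by $W_i$. The $m_\alpha$ and $H^0$ generate $H$, so $\gamma'_1=w\gamma_1$. Hence $\gamma$ and $\gamma'$ are both among the $\gamma^i$, and (c) follows.
\end{proof}

\section{Representations of $\tu G$}\label{s:hecke}

This section will be applied both to $\tu G$ and to a group on the dual side.

By localization, a genuine regular character of infinitesimal character $\mu/2$ is the same as a \emph{parameter of twist $\mu$}. This is a $K$-orbit $O$ on the flag variety, with an irreducible genuine $\tu K$-equivariant local system twisted by $\mu/2-\rho$ (see \cite{V3,RT}). Let $I_\gamma$ be its perverse extension by zero, and $J_\gamma$ its intermediate extension. They correspond to $I(\gamma)$ and $J(\gamma)$ in the Grothendieck group.

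Tensoring with the line bundles given by $\bbZ R$ preserves central characters. So we may regard the twist as an element of $\Lambda$.

\begin{lemma}\label{l:exist}
Let $O$ be an orbit with involution $\theta$. If $O$ carries a parameter of twist $\mu$, then $\theta R=R$, all imaginary roots lie in $R$, and:
\begin{itemize}
\item[(a)] an imaginary root is noncompact if and only if it is odd;
\item[(b)] $(\mu,\alpha+\theta\alpha)\equiv(\alpha,\theta\alpha)\pmod 2$ for all $\alpha\in R$.
\end{itemize}
If $R=\Sigma$, these conditions are also sufficient.
\end{lemma}

\begin{proof}
Let $Y=\bbZ\Sigma$. The lattice $Y^\theta$ is the fundamental group of the compact torus in the Cartan subgroup, so the cover defines a homomorphism $c:Y^\theta\to\bbZ/2$. Since $\rho\in X$, a parameter exists if and only if
\[
(\mu,t)\equiv c(t)\pmod 2\qquad\text{for all } t\in Y^\theta .
\]

By admissibility, an imaginary root $\alpha$ has $c(\alpha)=1$ exactly when it is noncompact. For a complex root $\alpha$ we claim that $c(\alpha+\theta\alpha)\equiv(\alpha,\theta\alpha)$. There are three cases.
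\begin{itemize}
\item If $(\alpha,\theta\alpha)=0$, the loop $\alpha+\theta\alpha$ comes from a homomorphism $SL(2,\bbC)\to G$, so $c$ vanishes on it.
\item If $(\alpha,\theta\alpha)=-1$, then $\alpha+\theta\alpha$ is a root. It is noncompact, because $\theta$ negates $[E_\alpha,\theta E_\alpha]$.
\item If $(\alpha,\theta\alpha)=1$, apply the Cayley transform in the real root $\alpha-\theta\alpha$. It fixes the loop, and turns $\alpha$ and $\theta\alpha$ into imaginary roots whose difference is noncompact. Exactly one of the two is noncompact.
\end{itemize}
This proves the claim and the necessity of the conditions.

For sufficiency it is enough to see that $Y^\theta$ is generated by the imaginary roots and the elements $\alpha+\theta\alpha$. Apply Lemma \ref{l:position} to $-\theta$. Modulo the span of the imaginary roots, $-\theta$ permutes a basis of simple roots. So the $\theta$-fixed vectors of this quotient are spanned by the $\alpha+\theta\alpha$.
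\end{proof}

\subsection{Hecke operators}
We use mixed Hodge modules with real twist (see \cite{DV}), but only their weights. Give each $J_\gamma$ weight $0$. Let $\cM$ be the free $\bbZ[v,v^{-1}]$-module on the $J_\gamma$, for all twists in $\Lambda$. A composition factor $J_\gamma$ of weight $-k$ is recorded as $v^kJ_\gamma$. Then
\begin{equation}\label{e:degree}
I_\gamma\in J_\gamma+\sum_{\gamma'}v\bbZ[v]\,J_{\gamma'},
\end{equation}
where only parameters on the boundary of the orbit of $\gamma$ occur in the sum. The \emph{bar involution} fixes each $J_\gamma$ and sends $v$ to $v^{-1}$.

For a simple root $\beta$ of $\Sigma$, let $H_\beta$ be the intertwining functor from twist $\mu$ to twist $s_\beta\mu$. It is convolution with the standard perverse kernel, normalized to have top weight $0$. At $v=1$ it is the action of $s_\beta$ on coherent families \cite{BB}.

If $(\mu,\beta)\notin2\bbZ$, the kernel is clean. Then $H_\beta$ permutes the irreducibles and $H_\beta^2=1$. If $(\mu,\beta)\in2\bbZ$, then $H_\beta-v$ is direct image followed by pullback along the $\mathbb P^1$-fibration of $\beta$. Hence $(H_\beta-v)(H_\beta+v^{-1})=0$. Moreover $H_\beta-v$ commutes with bar, by the decomposition theorem and the relative hard Lefschetz theorem. In both cases
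\begin{equation}\label{e:bar}
\ovl{H_\beta m}=H_\beta^{-1}\,\ovl m .
\end{equation}

Call $\beta$ \emph{neutral} if $(\mu,\beta)\notin\bbZ$. If $\alpha\in\Pi$ is not simple in $\Sigma$, any simple $\beta$ with $(\alpha,\beta)>0$ is neutral, and $s_\beta$ lowers the height of $\alpha$. So a sequence of neutral reflections makes $\alpha$ simple, and keeps $R^+$ positive. We define $H_\alpha$ on $\cM$ by conjugating with the corresponding operators. It satisfies \eqref{e:bar} and specializes to $s_\alpha$.

The \emph{type} of $\gamma$ is the pair $t=(\mu,\theta_\gamma)$. For $w\in W_R$, and for an odd root $\alpha$ with $\theta\alpha=\pm\alpha$, put
\[
wt=(w\mu,\,w\theta w^{-1}),\qquad t^\alpha=(s_\alpha\mu,\,s_\alpha\theta).
\]
Note that $(t^\alpha)^\alpha=t$. The operators $H_\alpha$ preserve central characters. Fix one central character. By Proposition \ref{p:lift}(c), we may then label the parameters by their types.

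\begin{lemma}[cf.\ \cite{RT}]\label{l:hecke}
Let $t$ be a parameter, let $\alpha\in\Pi$, and put $s=s_\alpha$. Then $st$ is a parameter, and so is $t^\alpha$ when it is defined. We have
\[
H_\alpha I_t=\begin{cases}
I_{st}&\alpha\text{ complex, and either odd or with }\theta\alpha>0,\\
I_{st}+(v-v^{-1})I_t&\alpha\text{ complex and even, }\theta\alpha<0,\\
-v^{-1}I_t&\alpha\text{ imaginary and even},\\
vI_t&\alpha\text{ real and even},\\
I_{t^\alpha}-vI_{st}&\alpha\text{ imaginary and odd},\\
vI_{st}+(1-v^2)I_{t^\alpha}&\alpha\text{ real and odd}.
\end{cases}
\]
A neutral operator permutes the standard objects and conjugates their involutions.
\end{lemma}

\begin{proof}
First let $\alpha$ be simple in $\Sigma$, possibly neutral. By proper base change we may work in the $\mathbb P^1$-bundle of type $\alpha$ swept out by the orbit, and compute on one line.

If $\alpha$ is complex, the line has two strata, a point and $\mathbb A^1$. The operator carries the standard object on the first to a standard object on the second. The reverse direction follows from the quadratic relation. If $\alpha$ is imaginary and even, it is compact by Lemma \ref{l:exist}. Then $I_t$ is a pullback, so $(H_\alpha-v)I_t=-(v+v^{-1})I_t$.

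If $\alpha$ is real, the orbit meets the line in $\bbC^\times$, where the local system is a sum of pieces of rank one. Such a piece has monodromies $e^{\pi i(n\pm\epsilon)}$ at the two poles. Here $n=(\mu/2-\rho,\alpha)$, and $\epsilon\in\frac12+\bbZ$ is a genuine weight of the cover of $SO(2)$.
\begin{itemize}
\item If $\alpha$ is even, both monodromies are $\pm i$. The direct image vanishes, so $H_\alpha I_t=vI_t$.
\item If $\alpha$ is neutral, both monodromies are nontrivial for either twist. Standard objects are therefore clean along the line, and the equivalence $H_\alpha$ permutes them.
\item If $\alpha$ is odd, exactly one of the two monodromies is trivial.
\end{itemize}

Now let $\alpha$ be imaginary and odd, hence noncompact. On the line, $I_t$ is supported at one or both poles. The operator takes a point mass at one pole to the clean extension of a rank one local system on the complement of that pole. The result is irreducible in the $\mathbb P^1$-bundle. Its stalk at the opposite pole is the original irreducible representation of the stabilizer. So its class is $I_{t^\alpha}-vI_{st}$.

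If $\alpha$ is real and odd, the monodromy computation shows that the intermediate extension across the poles is, on the line, a sum of sheaves of this kind. Its transform is thus supported at the poles, and $t$ arises from the preceding case. The last formula now follows from $H_\alpha^2=1$.

Finally, the formulas for a general $\alpha\in\Pi$ follow by conjugating with neutral operators.
\end{proof}

Call $\alpha\in\Pi$ an \emph{ascent} of $t$ if it is odd imaginary, or complex with $\theta\alpha>0$. Call it a \emph{descent} if it is odd real, or complex with $\theta\alpha<0$.

\begin{lemma}\label{l:extreme}
\begin{itemize}
\item[(a)] If $t$ has no ascent, then $J_t$ occurs in no standard object other than $I_t$.
\item[(b)] If $R=\Sigma$ and $t$ has no descent, then $I_t=J_t$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Apply neutral operators for complex simple roots with $\theta\beta>0$ as long as possible. This changes neither the hypothesis nor the conclusion. At the end, no simple root of $\Sigma$ is noncompact imaginary, or complex with $\theta\beta>0$. So the orbit is open, and the claim is clear.

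(b) Let $\Pi_r$ be the set of real simple roots. They are all even. By Lemma \ref{l:position}, the orbit $O$ of $t$ is open in the preimage $Z$ of a closed orbit on the partial flag variety of type $\Pi_r$.

Suppose that another orbit in $Z$ carries a parameter of twist $\mu$. No root of $\Pi_r$ is noncompact for it, so some root of $\Pi_r$ is a complex ascent. Lemma \ref{l:hecke} then gives a parameter on a larger orbit in $Z$. Repeating this, we reach $O$ by a reflection in a complex root of $\Pi_r$. This is impossible, since $\theta=-1$ on the span of $\Pi_r$. So the boundary of $O$ carries no parameter, and $I_t=J_t$.
\end{proof}

A \emph{class} is an equivalence class of parameters under the moves $t\mapsto s_\alpha t$ and $t\mapsto t^\alpha$, for $\alpha\in\Pi$. Call $t$ \emph{split} if it has no odd imaginary root.

\begin{lemma}\label{l:split}
Every class contains a split parameter $t_0$. Every member of the class is obtained from $t_0$ by moves $t\mapsto s_\alpha t$, and by moves $t\mapsto t^\alpha$ with $\alpha$ real.
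\end{lemma}

\begin{proof}
If $t$ has an odd imaginary root $\alpha$, we can conjugate by $W_R$ to put $\alpha$ in $\Pi$. Passing to $t^\alpha$ then lowers the dimension of the fixed space of $\theta$. So it suffices to show that the split members of a class are conjugate under $W_R$.

Define $[t]$ to be the $W_R$-orbit of $t$ if $t$ is split. Otherwise put $[t]=[t^\alpha]$ for an odd imaginary root $\alpha$. We show that this is well defined, by induction on the dimension of the fixed space.

Let $\beta\ne\pm\alpha$ be another odd imaginary root. If $(\alpha,\beta)=0$, then $(t^\alpha)^\beta=(t^\beta)^\alpha$. Otherwise we may assume $(\alpha,\beta)=1$. Then $\alpha-\beta$ is an even imaginary root, whose reflection fixes $t$ and exchanges $\alpha$ and $\beta$. In both cases $[t^\alpha]=[t^\beta]$.

By construction $[t]$ is constant on a class, which proves the lemma.
\end{proof}

\section{The dual sheaves}

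Let $\cM^*$ be the dual of $\cM$, with dual bases $I^*_\gamma$ and $J^*_\gamma$. Its bar involution fixes the $J^*_\gamma$. The operators
\[
H_\alpha^*=-{}^t(H_\alpha^{-1})
\]
satisfy \eqref{e:bar}. At $v=1$, we define the transpose of lifting. It sends a functional $\varphi$ of twist $\mu$ to the function $\cL\varphi$ on $\cX$ with value
\[
\cL\varphi(Q)=\varphi\big(\Lift_\mu I^{st}(Q)\big)
\]
on the orbit $Q$. Proposition \ref{p:lift} and \eqref{e:HS} give
\begin{equation}\label{e:L}
\cL(\varphi\circ s_\alpha)=s_\alpha\cL\varphi,\qquad \cL I_\gamma^*=C(H)\,1_{Q(\gamma)} .
\end{equation}

\begin{lemma}\label{l:grading}
Let $\alpha\in R$ be real for $t$, hence imaginary for $Q(t)$. It is noncompact for $Q(t)$ if and only if it is odd.
\end{lemma}

\begin{proof}
Let $\beta\in\Pi$ be complex. Then $I_t^*\circ s_\beta=I^*_{s_\beta t}$. By \eqref{e:L}, $Q(s_\beta t)$ is the other orbit meeting the lines of type $\beta$ through $Q(t)$. Its grading is that of $Q(t)$, transported by $s_\beta$. So we may assume that $\theta$ is in the position of Lemma \ref{l:position} on $R$. Noncompactness and parity are both additive modulo $2$, so we may also assume that $\alpha\in\Pi$.

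Put $Q=Q(t)$. If $\alpha$ is compact for $Q$, then $s_\alpha1_Q=1_Q$. If it is noncompact, then $s_\alpha1_Q$ is nonzero on an orbit with a different involution. On the other hand, Lemma \ref{l:hecke} gives
\[
I^*_t\circ s_\alpha=\begin{cases}I_t^*&\alpha\text{ even},\\ I^*_{s_\alpha t}+I^*_{t^\alpha}&\alpha\text{ odd}.\end{cases}
\]
Now apply \eqref{e:L}.
\end{proof}

Fix a class $\cT$ and a split parameter $t_0=(\mu_0,\theta_0)$ in it. The orbit $Q(t_0)$ lies in the copy of $\cB^\vee$ indexed by some $y$. Let $\widehat G$ be the simply connected cover of the derived group of $G^\vee(\lambda)$. Conjugation by $y$ is a Cartan involution for a real form of $\widehat G$. The orbits of its fixed group are the connected components of the $K_y$-orbits.

We apply Section \ref{s:hecke} to the admissible cover of this real form, with the twists in $\Lambda$ restricted to $R$. All its roots are even or odd. We mark the resulting objects with ${}^\vee$.

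Each component of $Q(t_0)$ carries a parameter of twist $\mu_0$. Indeed, condition (a) of Lemma \ref{l:exist} is Lemma \ref{l:grading}. Condition (b) is the same for $-\theta_0$ as for $\theta_0$, because $(\mu_0,2\alpha)$ is even for $\alpha\in R$. Choose one such parameter.

Its class is in bijection with $\cT$ by $(\mu,\theta)\leftrightarrow(\mu,-\theta|_R)$. To see this, note that the moves on the two sides correspond, and that all involutions in $\cT$ lie in $W_R\theta_0$, so they are determined by their restrictions to $R$. The bijection exchanges ascents and descents.

We obtain twisted perverse sheaves $I^\vee_t$ and $J_t^\vee$ on $\cB^\vee$, for $t\in\cT$. Let $d(t)$ be the dimension of their support.

\begin{prop}[cf.\ \cite{AT}]\label{p:dual}
The linear map $\phi$ given by $\phi(I^\vee_t)=(-1)^{d(t)}I^*_t$, for $t\in\cT$, intertwines $H_\alpha$ and $H^*_\alpha$. Its domain contains $J^\vee_t$, and
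\[
\phi(J_t^\vee)=(-1)^{d(t)}J_t^* .
\]
\end{prop}

\begin{proof}
The first statement is obtained by transposing the formulas of Lemma \ref{l:hecke}. Note that $d$ changes by one under a complex reflection and under $t\mapsto t^\alpha$. In the complex cases the two formulas are exchanged. The eigenvalues $-v^{-1}$ and $v$ are exchanged as well. If $\alpha$ is odd and real for $t$, then
\[
H^*_\alpha I^*_t=-I^*_{t^\alpha}-vI^*_{s_\alpha t},
\]
which is the formula for an odd imaginary root after the change of signs. The last case follows from $H_\alpha^2=1$.

We next show, by induction on $d(t)$, that $\ovl{I_t^\vee}$ lies in the domain of $\phi$ and that $\phi(\ovl{I^\vee_t})=\ovl{\phi(I_t^\vee)}$. Suppose that the dual parameter has a descent $\alpha$. Then
\[
I^\vee_t=H_\alpha I^\vee_{s_\alpha t}\qquad\text{or}\qquad I^\vee_t=H_\alpha I^\vee_{t^\alpha}+vI^\vee_{s_\alpha(t^\alpha)},
\]
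and the parameters on the right have smaller $d$. The claim follows from \eqref{e:bar}. If the dual parameter has no descent, then $t$ has no ascent. Lemma \ref{l:extreme} gives $I_t^\vee=J_t^\vee$ and $I_t^*=J_t^*$, so both are fixed by bar.

By \eqref{e:degree}, $J_t^\vee$ is the only bar-invariant element of $I_t^\vee+\sum v\bbZ[v]I^\vee_\delta$. Likewise $J_t^*$ is the only bar-invariant element of $I_t^*+\sum v\bbZ[v]I^*_\gamma$. The domain of $\phi$ is stable under bar, which acts triangularly. The usual Kazhdan-Lusztig construction therefore produces $J_t^\vee$ inside this domain. Then $(-1)^{d(t)}\phi(J^\vee_t)$ has the properties that characterize $J_t^*$.
\end{proof}

\section{Proof of the main Theorem}

From now on $v=1$. Locally on $\cB^\vee$, a twisted complex $M$ is an ordinary complex. So the Euler characteristic of its stalks is a well-defined constructible function, with the same characteristic cycle as $M$. Let $\cE(M)$ be the average of this function under the component group of $K_y$, extended by zero to $\cX$. For perverse $M$ we have $m_Q(\cE(M))=m_Q(M)$, the mean multiplicity of the introduction.

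The stalk of $H_\alpha M$ at $x$ is the compactly supported cohomology of $\ell_\alpha(x)\setminus\{x\}$, shifted by one. The coefficients are $M$ tensored with a local system of rank one, and this local system does not affect Euler characteristics. Hence
\begin{equation}\label{e:E}
\cE(H_\alpha M)=-s_\alpha\cE(M).
\end{equation}

\begin{theorem}\label{t:euler}
Let $t\in\cT$ have Cartan subgroup $\tu H$. Then $J_t^\vee$ is supported on the closure of a component of $Q(t)$, and
\[
\cL J_t^*=(-1)^{\dim Q(t)}\,\frac{C(H)}{m_{Q(t)}(J^\vee_t)}\;\cE(J_t^\vee).
\]
\end{theorem}

\begin{proof}
Both $\cE(I^\vee_{t_0})$ and $\cL\phi(I^\vee_{t_0})$ are positive multiples of $(-1)^{d(t_0)}1_{Q(t_0)}$. Choose $\kappa>0$ so that the map
\[
D=\cE-\kappa\,\cL\phi
\]
kills $I^\vee_{t_0}$. By \eqref{e:L}, \eqref{e:E} and Proposition \ref{p:dual}, we have $DH_\alpha=-s_\alpha D$. Also $D(I_t^\vee)$ is supported on orbits whose involution on $R$ is $-\theta_t$.

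Suppose that $D(I_t^\vee)=0$, and let $\alpha\in\Pi$. If $\alpha$ is odd and real for $t$, then
\[
H_\alpha I_t^\vee=I^\vee_{t^\alpha}-I^\vee_{s_\alpha t}.
\]
The functions $D(I^\vee_{t^\alpha})$ and $D(I^\vee_{s_\alpha t})$ are then equal and have disjoint supports, so both vanish. In every other case $H_\alpha I^\vee_t=\pm I^\vee_{s_\alpha t}$, so $D(I^\vee_{s_\alpha t})=0$. By Lemma \ref{l:split}, $D=0$.

Applying this to $I_t^\vee$ gives
\[
\cE(I^\vee_t)=(-1)^{d(t)}\kappa\,C(H)\,1_{Q(t)} .
\]
So the dual parameter lives on a component of $Q(t)$, and $d(t)=\dim Q(t)$. Moreover $\kappa\,C(H)=m_{Q(t)}(J_t^\vee)$, since both sides are the rank of the local system divided by the number of components of $Q(t)$. Applying $D=0$ to $J_t^\vee$ and using Proposition \ref{p:dual} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
A genuine irreducible $\tu\pi$ of infinitesimal character $\lambda/2$ is the value at $\lambda/2$ of $J_t$, for a unique parameter $t$ of twist $\lambda$ with $\tau(J_t)\cap S=\emptyset$. Put $C(\tu\pi)=C(H)$, where $\tu H$ is the Cartan subgroup of $t$.

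For $\alpha\in S$ we have $J_t^*\circ s_\alpha=J_t^*$. Proposition \ref{p:dual} gives $H_\alpha J^\vee_t=-J^\vee_t$, so $S\subset\tau(J_t^\vee)$. Therefore $J^\vee_t$ is the pullback of an irreducible twisted perverse sheaf on $\cB^\vee_S$. We define $P(\tu\pi)$ to be this sheaf, and put $Q_{\tu\pi}=Q(t)$. Smooth pullback preserves the multiplicities $m_Q$ and the differences of dimensions.

By Proposition \ref{p:lift}(a) and \eqref{e:eta}, the coefficient of $\tu\pi$ in $\Lift(\eta_Q)$ is
\[
J_t^*(\Lift_\lambda\eta_Q)=(-1)^{\dim Q}\sum_{Q'}m_Q(1_{Q'})\,\cL J^*_t(Q')=(-1)^{\dim Q}\,m_Q(\cL J_t^*).
\]
Theorem \ref{t:euler} evaluates the right side.
\end{proof}

The sheaf $P(\tu\pi)$ depends on the choice of one dual parameter in each class. The theorem shows that the ratios $m_Q/m_{Q_{\tu\pi}}$ do not.

\begin{example}
Let $G=SL(2,\bbR)$ and $\lambda=\rho$. The relevant group $K_y=O(2)$ has two orbits on $\mathbb P^1$, namely $Q=\{0,\infty\}$ and $\bbC^\times$. We have $\eta_Q=\bbC$.

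For an even oscillator representation, $P$ is a point mass and $C=1$. For an odd one, $C=2$ and $P$ has rank one on $\bbC^\times$, with nontrivial monodromy at exactly one pole. Thus $m_Q(P)=\frac12$ and $m_{\bbC^\times}(P)=1$. So $\Lift(\bbC)$ is the sum of the two even representations minus the sum of the two odd ones, as in \cite{Ts2}.
\end{example}

\section{Lifts of unipotent packets}

Let $(e,h,f)$ be an $\mathfrak{sl}_2$-triple with $e\in\cO^\vee$, and take $\lambda=h/2$. Let $W_e\subset W_R$ be the Weyl group of the roots which are even for $\lambda$. It is the integral Weyl group both for $\tu G$ and for the dual group.

Let $M$ be an irreducible module with regular infinitesimal character and integral Weyl group $W_e$, for either group. Write $\cF(M)$ for the family of representations of $W_e$ attached to $\Ann M$, and $a(\cF)$ for Lusztig's $a$-invariant. We order families so that a larger primitive ideal has a smaller family.

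Let $W_S$ be the Weyl group of $S$ and $n_S$ its number of reflections. Let $\cF_S$ be the family of the truncated induction $j_{W_S}^{W_e}(\sgn)$. We use the following facts from \cite{Jo,Lu,BV}.
\begin{itemize}
\item[(F1)] The associated variety of $\Ann M$ has dimension $N-2a(\cF(M))$, where $N$ is the number of roots of the ambient Lie algebra.
\item[(F2)] If $S\subset\tau(M)$, then $a(\cF(M))\ge n_S$, with equality exactly when $\cF(M)=\cF_S$.
\item[(F3)] If $S\cap\tau(M)=\emptyset$, the translate of $M$ to a point with singular set $S$ has maximal annihilator exactly when $\cF(M)=\cF_S\otimes\sgn$.
\end{itemize}

\begin{lemma}\label{l:family}
For a parameter $t$ of twist $\lambda$, we have $\cF(J^\vee_t)=\cF(J_t)\otimes\sgn$.
\end{lemma}

\begin{proof}
By Proposition \ref{p:dual}, the cell representations of $W_e$ containing $J_t$ and $J_t^\vee$ differ by $\sgn$. So it suffices to show that every constituent $\sigma$ of the cell representation of an irreducible $M$ lies in $\cF(M)$.

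The family of $\sigma$ is at most $\cF(M)$ by Casian \cite{Ca}; see also \cite{BMSZ}. For the converse, let $L_w$ be the irreducible Harish-Chandra bimodule indexed by $w\in W_e$. Derived tensor product with $L_w$ acts on the Grothendieck group by the Kazhdan-Lusztig element $C_w$. The image of this operator is spanned by modules killed by the left annihilator of $L_w$.

Some $C_w$, with $w$ in the two-sided cell of $\sigma$, acts nontrivially on $\sigma$. So some member of the cell of $M$ is killed by a primitive ideal in the family of $\sigma$. All members of a cell have the same family. Hence $\cF(M)$ is at most the family of $\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:unip}]
The element $e$ is even in the Lie algebra of $G^\vee(\lambda)$. Its orbit $\cO'$ under this group is the Richardson orbit of $\cB^\vee_S$, of dimension $|R|-2n_S$. By \cite[Theorem 27.10]{ABV}, the orbits $Q_\psi$ of the unipotent parameters attached to $\cO^\vee$ are exactly the orbits in $\cX_S$ whose conormal bundle has moment image meeting $\cO'$.

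Let $\tu\pi$ be the value of $J_t$ at $\lambda/2=h/4$. By Theorem \ref{t:main}, $\tu\pi$ occurs in some $\Lift(\eta_\psi)$ if and only if the moment image of the characteristic variety of $P(\tu\pi)$ meets $\cO'$.

This moment image lies in $\ovl{\cO'}$. It is the associated variety of the dual module given by $J_t^\vee$ \cite{BoB}. By (F1) and (F2), it meets $\cO'$ if and only if $\cF(J_t^\vee)=\cF_S$. By Lemma \ref{l:family} and (F3), this holds if and only if $\Ann\tu\pi$ is maximal.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:triv}]
The dual group is adjoint, so there is only one unipotent parameter $\psi$ attached to the principal orbit. For it, $\eta_\psi=\pm\bbC$ \cite[Chapter 27]{ABV}. At the regular infinitesimal character $\rho/2$, the annihilator is maximal exactly when the $\tau$-invariant is. Apply Theorem \ref{t:unip}.
\end{proof}

\begin{remark}\label{r:compare}
Corollary \ref{c:triv} disagrees with parts (a) and (c) of \cite[Theorem 1.1]{Ts3}. These state that the lift vanishes for $Spin(2p+3,2p-1)$, and vanishes on one central character for $Spin(2p+1,2p-1)$. Here is a direct check which uses only Proposition \ref{p:lift}(b).

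The fundamental Cartan subgroup $H$ is connected. So every standard module of $G$ on $H$ with infinitesimal character $\rho$ has coefficient $\pm1$ in Zuckerman's formula for $\bbC$. Hence every genuine standard module on $\tu H$ with infinitesimal character $\rho/2$ has nonzero coefficient in the standard module expansion of $\Lift(\bbC)$. Such modules exist for the central characters in question, by \cite[Section 2.2]{Ts3}. So the corresponding parts of $\Lift(\bbC)$ are nonzero.
\end{remark}

The last argument adapts the proof of \cite[Proposition 5.10]{BV}. See Ma and Yu \cite{MY} for weak unipotence of other families of ideals.

\begin{proof}[Proof of Corollary \ref{c:unitary}]
Let $\tu\pi$ be the value of $J_t$ at $\lambda/2$, with maximal annihilator. We must show that a tensor product of $\tu\pi$ with a finite-dimensional module has no subquotient whose infinitesimal character is shorter than $\lambda/2$. So suppose that the coherent family $J_t$ is nonzero at $\nu\in\lambda/2+X$.

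Choose $w\in W_R$ so that $w\nu$ is nonnegative on $R^+$, and let $S'\subset\Pi$ be its singular set. The family $wJ_t$ is nonzero at $w\nu$. So it has a constituent $J_{t'}$ with $\tau(J_{t'})\cap S'=\emptyset$. As in the proof of Theorem \ref{t:main}, $J^\vee_{t'}$ is pulled back from $\cB^\vee_{S'}$.

By Proposition \ref{p:dual}, $J_t^\vee$ occurs in $w^{-1}J^\vee_{t'}$. Coherent continuation does not enlarge associated varieties, and the associated variety of $J_t^\vee$ meets $\cO'$. Therefore $e$ is conjugate into the nilradical of the parabolic subalgebra of type $S'$.

All eigenvalues of $\operatorname{ad}(2w\nu)$ on this nilradical are at least $1$. Among real semisimple elements for which $e$ lies in the sum of the eigenspaces with eigenvalue at least $1$, the element $h/2$ is shortest \cite[Lemma 5.7]{BV}. Hence $|2\nu|\ge|\lambda|$, as required.

The vanishing of a translation functor on a module depends only on its annihilator. So $\Ann\tu\pi$ is weakly unipotent, and in particular very weakly unipotent in the sense of \cite{DM}. By \cite[Theorem 5.22]{DM}, an irreducible Hermitian module is unitary if its associated cycle is irreducible and its annihilator is maximal and very weakly unipotent. That theorem allows nonlinear groups, and gives the last assertion.
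\end{proof}

\end{document}
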